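# The Ritz projection on arbitrarily graded meshes: stability and counterexamples

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study whether finite element estimates in non-energy norms survive unrestricted mesh grading. For linear elements on convex polygons they do, provided the circumcentric dual cells have uniformly positive area. This covers shape-regular Delaunay meshes, meshes with minimum angle above 30°, and all newest vertex bisection refinements of right isosceles meshes. We prove stability in $W^{1,p}(\omega)$ for all $1<p<\infty$ and $\omega\in A_p$, maximum-norm estimates with one logarithm, and an $L^2$ estimate in terms of the local mesh size. Shape regularity alone does not suffice: for every $p\ne2$, stability in $W^{1,p}$ can fail even for newest vertex bisection. In three dimensions the Galerkin approximations of a smooth function can be unbounded. We also prove a conjecture of Mengesha, Otárola and Salgado for simplicial meshes.

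## 1. Introduction

Let $\Omega\subset\mathbb R^d$ be a bounded convex polytope and $\mathcal T$ a conforming simplicial mesh. Let $V\subset H^1_0(\Omega)$ consist of the continuous piecewise polynomials of degree at most $k$. The Ritz projection $R:W^{1,1}_0(\Omega)\to V$ is defined by
$$(\nabla Ru,\nabla\varphi)=(\nabla u,\nabla\varphi)\qquad(\varphi\in V).$$
We write $h(x)=h_T=\operatorname{diam}T$ for $x\in T$, and $\ell=1+\log(\operatorname{diam}\Omega/h_{\min})$. The norm of $L^p(\Omega)$ is $\|\cdot\|_p$, $M$ is the Hardy–Littlewood maximal operator, and $A_p$ is the Muckenhoupt class.

### Known results

*Quasi-uniform meshes.* Stability in $W^{1,p}$ is due to Rannacher and Scott [RS] in the plane and to [GLRS] on convex polyhedra. For stability in $L^\infty$ up to a logarithm, see [Sch, LL]. Diening, Rolfes and Salgado [DRS1] proved $|\nabla Ru|\le CM[\nabla u]$ for $d\le3$; see also [DRS2].

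Mengesha, Otárola and Salgado [MOS] used this estimate to approximate quasilinear problems in weighted spaces. Their discrete inf-sup condition requires a coefficient of small oscillation, and they conjecture that continuity suffices.

*Restricted grading.* There is a $W^{1,\infty}$ estimate for slowly varying mesh size [DLSW], and $W^{1,p}$ stability for prescribed corner gradings [Li]. Estimates in $L^2$ in terms of the local mesh size also restrict its variation [DSt, Ma].

*Unrestricted grading.* Stability in $W^{1,p}$ is known for $p$ close to 2, by Badr and Russ [BR] and Gantumur [Ga]. Diening and Storn [DS] prove a related fractional estimate. Gantumur proves optimality of an adaptive method in $W^{1,p}$ for general $p$ by assuming stability [Ga, Assumption 2.4]. Diening, Scharle and Süli [DSS] prove Hölder bounds on nonobtuse meshes, and ask whether the classical results hold under shape regularity alone.

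### New results

Let $d=2$. For an interior edge $[z,y]$ with opposite angles $\beta,\beta'$, put $w_{zy}=\frac12(\cot\beta+\cot\beta')$. Let $h_z$ be the length of the longest edge at the vertex $z$.

**Definition.** Let $\theta,\kappa>0$. A triangulation is *$(\theta,\kappa)$-admissible* if all its angles are at least $\theta$ and
$$m_z:=\sum_{y\sim z}w_{zy}|y-z|^2\ge\kappa h_z^2\quad\text{at every interior vertex }z.$$

The number $m_z/4$ is the signed area of the polygon of circumcentres around $z$. Individual weights may be negative, and no grading condition is imposed.

**Lemma 1.** *A triangulation with angles at least $\theta$ is admissible in each of the following cases, with $\kappa$ depending only on $\theta$ and $\tau$.*

1. *It is Delaunay, that is, all $w_{zy}\ge0$.*
2. *Any two angles of a triangle differ by at most $\pi/2-\tau$, where $\tau>0$. This holds if $\theta>\pi/6$.*

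*Proof.* In case 1, the edges at $z$ have comparable lengths, and $\sum_yw_{zy}=\|\nabla\phi_z\|_2^2\ge c$ for the hat function $\phi_z$. In case 2, a triangle with circumradius $r$, angle $\alpha$ at $z$ and other angles $\beta,\gamma$ contributes to $m_z$ the amount
$$r^2(\sin2\beta+\sin2\gamma)=2r^2\sin\alpha\cos(\beta-\gamma)\ge ch_z^2.$$
Finally, $|\beta-\gamma|\le\pi-3\theta$. ∎

Newest vertex bisection (NVB) creates at most four shapes from each initial triangle, so case 2 is a finite check for a whole NVB family. It holds for right isosceles triangles bisected at the hypotenuse.

**Theorem A.** *Let $\Omega$ be a convex polygon, let $k=1$, and let $\mathcal T$ be $(\theta,\kappa)$-admissible. For $u\in W^{1,1}_0(\Omega)$:*

*(a) $\|\nabla Ru\|_{L^p(\omega)}\le C\|\nabla u\|_{L^p(\omega)}$ for all $1<p<\infty$ and $\omega\in A_p$.*

*(b) For almost every $x$,*
$$|\nabla Ru(x)|\le C\int_\Omega\frac{|\nabla u(y)|\,dy}{(h(x)+|x-y|)^2}.$$
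*Hence $\|\nabla Ru\|_\infty\le C\ell\|\nabla u\|_\infty$. The factor $\ell$ is sharp.*

*(c) $\|Ru\|_\infty\le C\ell\|u\|_\infty$.*

*(d) $\|u-Ru\|_2\le C\inf_{\chi\in V}\|h\nabla(u-\chi)\|_2$. In particular, $\|u-Ru\|_2\le C\|h^2D^2u\|_2$ if $u\in H^2(\Omega)$.*

*In (c) and (d), $C$ depends only on $\theta,\kappa$. In (a) and (b) it also depends on $\Omega$, and in (a) on $p$ and $[\omega]_{A_p}$.*

Applying (a)–(c) to $u-\chi$ gives the corresponding best approximation estimates. Part (a), with [Ga, Lemma 2.5], verifies Gantumur's assumption for every $1<p<\infty$ on these meshes.

Some geometric condition beyond shape regularity is necessary.

**Theorem B.** *Let $d=2$ and $k\ge1$, or $d=3$ and $k=1$. For every $\delta>0$ there are a convex polytope $\Omega$, a function $u\in C_c^\infty(\Omega)$, and uniformly shape-regular meshes with $h_j:=h_{\min}(\mathcal T_j)\to0$, such that*
$$\|\nabla R_ju\|_p\ge c\,h_j^{\,\delta-d(1/2-1/p)}\quad(2\le p\le\infty),\qquad \|R_ju\|_\infty\ge c\,h_j^{\,\delta+1-d/2}.$$
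*Consequently, for each $p\in(1,\infty]\setminus\{2\}$, stability in $W^{1,p}$ fails on some shape-regular family.*

*For $d=2$, $\Omega$ is a square and the meshes are NVB refinements of one mesh with six triangles. Moreover, for each $p>2$, such an NVB family contains meshes with $h_{\max}\to0$ on which $\|\nabla Ru\|_p\to\infty$ for one fixed $u\in C^\infty(\bar\Omega)\cap H^1_0(\Omega)$.*

Energy stability, inverse estimates and Sobolev's inequality give the same powers with $\delta=0$ as upper bounds (for $\|Ru\|_\infty$, when $d=3$). These elementary bounds are therefore essentially optimal over all shape-regular families. Likewise, the intervals around $p=2$ in [BR, Ga] must depend on the family.

Finally, let $A\in C(\bar\Omega;\mathbb R^{d\times d})$ be symmetric and positive definite. For $F\in L^1(\Omega)^d$ put $P_AF=\nabla v$, where $v\in V$ solves
$$(A\nabla v,\nabla\varphi)=(F,\nabla\varphi)\qquad(\varphi\in V).$$
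This operator is self-adjoint. We write $P=P_I$, so that $\nabla Ru=P\nabla u$.

**Theorem C.** *Let $k=1$, $1<p<\infty$ and $\omega\in A_p$. Then $P_A$ is bounded on $L^p(\omega)$, uniformly in the mesh, in both of the following cases:*

1. *$d\in\{2,3\}$, the meshes are quasi-uniform, and $A$ is arbitrary as above.*
2. *$d=2$, the meshes are $(\theta,\kappa)$-admissible, and $A=a(x)I$.*

By the Hahn–Banach theorem, this bound is equivalent to the weighted discrete inf-sup condition. Case 1 thus proves the conjecture of [MOS, §5.2] for simplicial meshes.

We do not prove positive results on strongly graded meshes for $k\ge2$, for $d=3$, or on nonconvex domains.

## 2. A Miranda–Talenti inequality for linear elements

Sections 2 and 3 use the hypotheses of Theorem A. Sums over $e$ run over interior edges.

Let $v$ be continuous and piecewise affine. For $e=T^+\cap T^-$, set $J_e(v)=(\nabla v|_{T^+}-\nabla v|_{T^-})\cdot n$, where the unit normal $n$ points into $T^+$. Integration by parts gives
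$$(\nabla v,\nabla u)=-\sum_eJ_e(v)\int_eu\qquad(u\in W^{1,1}_0(\Omega)).\tag{1}$$
At an interior vertex $z$ define
$$\Delta_zv:=-(\nabla v,\nabla\phi_z)=\sum_{y\sim z}w_{zy}(v(y)-v(z))=\tfrac12\sum_{e\ni z}|e|J_e(v).\tag{2}$$

The next result is a localized discrete form of $\|D^2u\|_2\le\|\Delta u\|_2$. In discrete Miranda–Talenti inequalities such as [KS], the jumps appear on the right-hand side. Here they are the quantity being estimated. The local step adapts the classical Fourier proof of Minkowski's inequality for mixed areas.

**Proposition 2.** *Let $v$ be continuous and piecewise affine, and let $\eta_z$ be real numbers attached to the vertices. Suppose $v$ is constant on each boundary edge that has an endpoint $z$ with $\eta_z\ne0$. Then, with $C=C(\theta,\kappa)$,*
$$\sum_{e=[z,y]}(\eta_z^2+\eta_y^2)J_e(v)^2\le C\sum_{z\text{ interior}}\eta_z^2\frac{|\Delta_zv|^2}{h_z^2}+C\sum_{e=[z,y]}(\eta_y-\eta_z)^2\frac{|v(y)-v(z)|^2}{|e|^2}.\tag{3}$$

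*Proof.* Fix a vertex $z$ with $\eta_z\neq0$. In polar coordinates at $z$, write $v=v(z)+rf(t)$, and call $f$ the profile of $v$. It satisfies $f''+f=0$ between the edge directions $t_e$, and $f'$ jumps by $J_e(v)$ at $t_e$.

Put $\mathcal B(f,g)=\int(f'g'-fg)\,dt$. If $g$ is periodic (for interior $z$) or vanishes at both ends of the angular interval (for boundary $z$), then
$$\mathcal B(f,g)=-\sum_{e\ni z}J_e(v)\,g(t_e).\tag{4}$$

If $\tilde f=f-\xi\cdot(\cos t,\sin t)$, then $\tilde f^2+\tilde f'^2=|\nabla v-\xi|^2$ on each sector. Hence
$$\sum_{e\ni z}J_e(v)^2\le\frac4\theta\,\|f-\xi\cdot(\cos t,\sin t)\|_{H^1}^2\qquad(\xi\in\mathbb R^2).\tag{5}$$
We also use that $\mathcal B(g,g)\ge\frac35\|g\|_{H^1}^2$ when $g$ has only frequencies $\ge2$.

*Boundary vertices.* By convexity, we may take the angular interval to be $[0,t_0]$ with $t_0\le\pi$. The profile vanishes at both ends. Extend it by zero to $[0,\pi]$ and expand it in a sine series. The first mode does not contribute to $\mathcal B$, so (5) gives
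$$\sum_{e\ni z}J_e(v)^2\le C\mathcal B(f,f).\tag{6}$$

*Interior vertices.* Let $q$ be the profile of the nodal interpolant of $|x-z|^2$. Then $q(t_e)=|e|$ and $|q|\le Ch_z$. By (2) and (4),
$$\mathcal B(f,q)=-2\Delta_zv,\qquad\mathcal B(q,q)=-2m_z.$$
Write $f=a/\sqrt{2\pi}+f_1+f_2$ and $q=b/\sqrt{2\pi}+q_1+q_2$, where $f_1,q_1$ have frequency 1 and $f_2,q_2$ have frequencies $\ge2$. Then $\mathcal B(q_2,q_2)=b^2-2m_z$ and $b^2\le Ch_z^2$. Admissibility therefore gives $\gamma=\gamma(\theta,\kappa)\in(0,1)$ with
$$b^2\ge2\kappa h_z^2,\qquad\mathcal B(q_2,q_2)\le(1-\gamma)b^2.$$
Since $ab=\mathcal B(f_2,q_2)+2\Delta_zv$, the Cauchy–Schwarz and Young inequalities yield
$$a^2\le(1-\tfrac\gamma2)\mathcal B(f_2,f_2)+Ch_z^{-2}|\Delta_zv|^2.$$
Now $\mathcal B(f,f)=\mathcal B(f_2,f_2)-a^2$. Together with (5), this gives
$$\sum_{e\ni z}J_e(v)^2\le C\big(a^2+\mathcal B(f_2,f_2)\big)\le C_1\mathcal B(f,f)+C_2h_z^{-2}|\Delta_zv|^2.\tag{7}$$

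*Summation.* By (6) and (7), the profile $f_z$ at $z$ satisfies
$$\mathcal B(f_z,f_z)\ge c\sum_{e\ni z}J_e(v)^2-Ch_z^{-2}|\Delta_zv|^2,$$
with the last term absent on the boundary. For $e=[z,y]$ we have $f_z(t_e)=(v(y)-v(z))/|e|$, which changes sign when $z$ and $y$ are exchanged. So (4) gives
$$\sum_z\eta_z^2\,\mathcal B(f_z,f_z)=\sum_{e=[z,y]}(\eta_y^2-\eta_z^2)J_e(v)\frac{v(y)-v(z)}{|e|}.$$
Factor $\eta_y^2-\eta_z^2$ and apply Young's inequality. ∎

If $\eta$ is a Lipschitz function, the last sum in (3) is at most $C\operatorname{Lip}(\eta)^2\int|\nabla v|^2$. The integral need only extend over triangles with a vertex where $\eta\ne0$.

**Proof of Theorem A(d).** Let $\psi$ be $u$ minus its Scott–Zhang interpolant in $V$. The local interpolation and trace estimates give
$$\|\psi\|_2^2+\sum_e\Big(\int_e\psi\Big)^2\le C\|h\nabla u\|_2^2.$$
Define $g\in V$ by $(\nabla g,\nabla\varphi)=(R\psi,\varphi)$ for $\varphi\in V$. Taking $\eta=1$ in (3) gives $\sum_eJ_e(g)^2\le C\|R\psi\|_2^2$. By (1),
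$$\|R\psi\|_2^2=(\nabla g,\nabla\psi)\le C\|R\psi\|_2\|h\nabla u\|_2.$$
Since $u-Ru=\psi-R\psi$, we get $\|u-Ru\|_2\le C\|h\nabla u\|_2$. Now replace $u$ by $u-\chi$. ∎

**Proof of Theorem A(c).** Fix an interior vertex $z_0$, and define $g\in V$ by $(\nabla g,\nabla\varphi)=\varphi(z_0)$. An inverse estimate and $\|g\|_p\le C\sqrt p\,|\Omega|^{1/p}\|\nabla g\|_2$, with $p=2\ell$, give $|g(z_0)|\le C\ell^{1/2}\|\nabla g\|_2$. Thus $\|\nabla g\|_2^2\le C\ell$.

Take $\eta(x)=h_{z_0}+|x-z_0|$ in (3). This gives $\sum_e(\eta_z^2+\eta_y^2)J_e(g)^2\le C\ell$. On a triangle containing $e=[z,y]$ we have $\eta\le C(\eta_z+\eta_y)$, so
$$\sum_e\frac{|e|^2}{\eta_z^2+\eta_y^2}\le C\int_\Omega\eta^{-2}\le C\ell.$$
Hence $\sum_e|e||J_e(g)|\le C\ell$. Apply (1) to $Ru(z_0)=(\nabla g,\nabla u)$. ∎

## 3. Gradient estimates

Constants may now depend on $\Omega$.

Intersecting triangles have comparable diameters. Disjoint triangles satisfy
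$$\operatorname{dist}(T,T')\ge c\max(h_T,h_{T'}).\tag{8}$$
Indeed, the sum of the hat functions of the vertices of $T$ is 1 on $T$, is 0 on $T'$, and has gradient at most $C/h_T$ on the convex set $\Omega$.

Fix $x_0\in T_0\in\mathcal T$. Write $h_0=h_{T_0}$, $B_r=B_r(x_0)$ and $\Omega_r=\Omega\cap B_r$. By the preceding facts there is $K=K(\theta)\ge2$ such that, for $r\ge h_0$,
$$\text{every triangle meeting }B_r\text{ lies in }B_{Kr},\qquad\sum_{e\cap B_r\ne\emptyset}|e|^2\le Cr^2.\tag{9}$$
Define the mean oscillation $O_r(G)=\inf_{\xi\in\mathbb R^2}r^{-2}\int_{\Omega_r}|G-\xi|$.

**Proposition 3.** *There is $\alpha=\alpha(\theta,\kappa,\Omega)>0$ with the following property. If $v\in V$ and $\Delta_zv=0$ at all interior vertices in $B_\rho$, then*
$$\|\nabla v\|_{L^\infty(\Omega_{\rho/2})}\le C\rho^{-2}\|\nabla v\|_{L^1(\Omega_\rho)},\tag{10}$$
$$O_r(\nabla v)\le C(r/\rho)^\alpha\rho^{-2}\|\nabla v\|_{L^1(\Omega_\rho)}\qquad(h_0\le r\le\rho/2).\tag{11}$$

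*Proof.* We may assume $\rho\le\operatorname{diam}\Omega$, since otherwise $v=0$. Let $G_t$ be the mean of $\nabla v$ on $\Omega_t$, and set
$$E(t)=\sum_{e\cap B_t\ne\emptyset}J_e(v)^2,\qquad W(t)=\sum_{e\cap B_t\ne\emptyset}|e||J_e(v)|.$$

*Step 1: a Poincaré inequality.* For $t\le\rho$, the convex set $\Omega_t$ contains a disc of radius $ct$. The total variation of $\nabla v$ in $\Omega_t$ is at most $W(t)$. The Sobolev–Poincaré and trace inequalities for BV functions give
$$\|\nabla v-G_t\|_{L^2(\Omega_t)}+\|\nabla v-G_t\|_{L^1(\partial\Omega_t)}\le CW(t).\tag{12}$$
A side of $\Omega$ that meets $B_{t/2}$ has length at least $ct$ inside $B_t$, and the tangential derivative of $v$ vanishes on it. So the component of $G_t$ along that side is at most $CW(t)/t$.

Let $\xi_t$ be the projection of $G_t$ onto the subspace orthogonal to all such sides. Since $\Omega$ has finitely many sides, $|\xi_t-G_t|\le CW(t)/t$. Hence
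$$\|\nabla v-\xi_t\|_{L^2(\Omega_t)}\le CW(t).\tag{13}$$

*Step 2: decay.* We use Widman's hole-filling argument. Put $K_1=2K^2$ and let $K_1h_0\le t\le\rho$. Choose $\eta=1$ on $B_{t/(2K)}$ and $\eta=0$ outside $B_{t/K}$, with Lipschitz constant $C/t$. Proposition 2 applies to $v-\xi\cdot x$ for $\xi\in\{0,\xi_t\}$. With (9), it gives
$$E(t/K_1)\le Ct^{-2}\|\nabla v-\xi\|_{L^2(\Omega_t)}^2.\tag{14}$$

Let $\lambda\le1/K_1$ and $\lambda t\ge h_0$. By Cauchy–Schwarz and (9),
$$W(t)\le C\lambda t\,E(\lambda t)^{1/2}+Ct\big(E(t)-E(\lambda t)\big)^{1/2}.$$
Then (13) and (14) yield
$$E(\lambda t)\le C\lambda^2E(\lambda t)+C\big(E(t)-E(\lambda t)\big).$$
Fix $\lambda$ with $C\lambda^2\le\frac12$. It follows that $E(\lambda t)\le\vartheta E(t)$ for a fixed $\vartheta<1$.

Put $N_\rho=\rho^{-1}\|\nabla v\|_{L^2(\Omega_\rho)}$. Iteration, and (14) with $\xi=0$, give $E(r)\le C(r/\rho)^{2\alpha}N_\rho^2$ for $h_0\le r\le\rho/K_1$. By (12) and (9),
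$$r^{-1}\|\nabla v-G_r\|_{L^2(\Omega_r)}\le C(r/\rho)^\alpha N_\rho\qquad(h_0\le r\le\rho),\tag{15}$$
the range $r\ge\rho/K_1$ being trivial.

Summing (15) over dyadic radii, and using $|T_0|\ge ch_0^2$, we get
$$\big|\nabla v|_{T_0}\big|\le CN_\rho.\tag{16}$$
This also holds for $\rho<h_0$, because then $|T_0\cap B_\rho|\ge c\rho^2$.

*Step 3: passing to $L^1$.* Let $s(x)=\rho-|x-x_0|$ and $m=\operatorname{ess\,sup}_{\Omega_\rho}s^2|\nabla v|$. On $B_{s(x)/2}(x)$ we have $|\nabla v|\le4m/s(x)^2$. Applying (16) on these balls gives $m^2\le Cm\|\nabla v\|_{L^1(\Omega_\rho)}$, which proves (10). Finally, (11) follows from (10) and from (15) with $\rho/2$ in place of $\rho$. ∎

**Proof of Theorem A(a).** We prove that $P$ is bounded on $L^p(\omega)$, using the sharp maximal function as in [DDO]. Put $M^\#G(x_0)=\sup_{r>0}O_r(G)$ and $M_sF=(M|F|^s)^{1/s}$.

Suppose $P$ is uniformly bounded on $L^s$, as it is for $s=2$. We claim that
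$$M^\#(PF)\le CM_sF.\tag{17}$$

First let $r\ge h_0$. Split $F=\sum_{j\ge0}F_j$, where $F_0=F1_{B_{2Kr}}$ and, for $j\geq1$, $F_j$ is the restriction of $F$ to $B_{2^{j+1}Kr}\setminus B_{2^jKr}$. The $L^s$ bound gives
$$(2^jr)^{-2}\|PF_j\|_{L^1(\Omega_{2^jr})}\le CM_sF(x_0)\qquad(j\ge0).$$
For $j\ge1$, (9) shows that the function $v_j\in V$ with $\nabla v_j=PF_j$ satisfies Proposition 3 with $\rho=2^jr$. Thus $O_r(PF_j)\le C2^{-j\alpha}M_sF(x_0)$ for all $j\ge0$, and we sum over $j$.

If $ch_0\le r<h_0$, then $O_r(PF)\le CO_{h_0}(PF)$. If $r<ch_0$, then by (8) the ball $B_r$ meets only triangles touching $T_0$. These have area at least $ch_0^2$, and $PF$ is constant on each, so $O_r(PF)\le CO_{Kh_0}(PF)$. This proves (17).

The weighted Fefferman–Stein inequality on bounded John domains [DRuS, Theorem 5.23] states that
$$\|G\|_{L^p(\omega)}\le C\|M^\#G\|_{L^p(\omega)}\quad\text{if }\textstyle\int_\Omega G=0,\ 1<p<\infty,\ \omega\in A_p.$$
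It applies to $G=PF$. With $s=2$ and $\omega=1$, (17) gives the $L^p$ bound for $p>2$, and duality gives it for all $1<p<\infty$. So (17) holds for every $s>1$. Given $\omega\in A_p$, choose $s\in(1,p)$ with $\omega\in A_{p/s}$. Then $M_s$ is bounded on $L^p(\omega)$, and so is $P$. ∎

**Proof of Theorem A(b).** Fix $x_0$ in the interior of $T_0$ and a unit vector $\zeta$. Define $g\in V$ by $\nabla g=P(\zeta1_{T_0}/|T_0|)$. Then $\zeta\cdot PF(x_0)=(F,\nabla g)$ and $\|\nabla g\|_2\le C/h_0$.

If $r\ge h_0$ and $F=0$ on $B_{Kr}$, then (10) gives $|PF(x_0)|\le Cr^{-1}\|F\|_2$. By duality,
$$\|\nabla g\|_{L^2(\Omega\setminus B_r)}\le C/(h_0+r)\qquad(r\ge0).$$

On triangles touching $T_0$, an inverse estimate gives $|\nabla g|\le Ch_0^{-2}$. For $y$ in any other triangle, (8) gives $\rho:=\operatorname{dist}(y,T_0)\ge c(h_0+|y-x_0|)$. Applying (10) on $B_{\rho/2}(y)$ gives $|\nabla g(y)|\le C\rho^{-2}$. Therefore
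$$|PF(x)|\le C\int_\Omega\frac{|F(y)|\,dy}{(h(x)+|x-y|)^2}.\tag{18}$$

*Sharpness.* Divide $(-1,1)^2$ into eight right isosceles triangles meeting at 0. Perform $2n$ rounds of bisecting, at the hypotenuse, the triangles containing 0. Then $\ell\simeq n$, and the rings $Z_j=\{2^{-j}\le|x|_\infty\le2^{1-j}\}$, $1\le j\le n$, carry similar meshes of 16 triangles.

Take $g$ as above, with $0\in T_0$ and $\zeta=(1,0)$. For $2\le j\le n$, let $\psi_j\in V$ equal $x_1$ inside the ring $Z_j$ and 0 outside it. Let $a$ be the affine function that agrees with $g$ on one triangle of $Z_j$. Then
$$1=(\nabla(g-a),\nabla\psi_j)=-\sum_{e\subset Z_j}J_e(\psi_j)\int_e(g-a)\le C4^{-j}\sum_{e\subset Z_j}|J_e(g)|.$$
Hence $\sum_e|e|^2|J_e(g)|\ge c(n-1)$.

The function $u=-\sum_{e=[z,y]}\operatorname{sgn}(J_e(g))\,|e|\,\phi_z\phi_y$ satisfies $\|\nabla u\|_\infty\le C$. By (1),
$$\partial_1Ru|_{T_0}=\tfrac16\sum_e|e|^2|J_e(g)|\ge c(n-1).\qquad∎$$

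In particular, the estimate $|\nabla Ru|\le CM[\nabla u]$ of [DRS1] fails on these standard meshes, although (a) holds.

## 4. Counterexamples

Flat elements impose approximate linear constraints on finite element functions, as is known from [BA, Ku]. We use elements of small but *fixed* flatness in a self-similar mesh. The constraints then produce a discrete harmonic function with a spurious singularity.

### 4.1 A general criterion

Let $\Omega$ be a convex polytope with $0\in\partial\Omega$, and let $\mathcal C$ be its closed tangent cone at 0. Let $\Phi$ be one half times an orthogonal map, with $\Phi\mathcal C=\mathcal C$. For each small $\varepsilon>0$, suppose we have:

- a locally finite conforming triangulation $\mathcal T_\infty$ of $\bar\Omega\setminus\{0\}$;
- a finite union $\Gamma$ of its facets, which meets each ray of $\mathcal C$ exactly once.

Let $D$ be the union of the segments from 0 to $\Gamma$. Assume that $\bar\Omega$ coincides with $\mathcal C$ near $D$, and that $\Phi$ maps each simplex in $D$ to a simplex in $D$.

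Put $D_0=\overline{D\setminus\Phi D}$. Assume that $D_0$ and $\Gamma$ consist of a fixed number of simplices and lie in a fixed annulus $\{c\le|x|\le C\}$, independently of $\varepsilon$.

Let $X$ be the space of continuous piecewise polynomials of degree at most $k$ on $D\setminus\{0\}$ that vanish on $\partial\Omega$ and have finite norm $\|v\|=\|\nabla v\|_{L^2(D)}$. This is a Hilbert space. Define
$$Sv=2^{1-d/2}\,v\circ\Phi|_D,\qquad\text{so that}\qquad\|Sv\|=\|\nabla v\|_{L^2(\Phi D)}.$$

Let $\mathcal T_j$ agree with $\mathcal T_\infty$ outside $\Phi^jD$, and fill $\Phi^jD$ with the cones from 0 over the facets of $\Phi^j\Gamma$. For fixed $\varepsilon$ these meshes contain finitely many shapes, and $h_j\simeq2^{-j}$. Denote their finite element spaces by $V_j$.

**Proposition 4.** *Suppose the following hold with constants independent of $\varepsilon$.*

1. *Every hat function satisfies $\|\nabla\phi_z\|_{L^2(D_0)}^2\le C/\varepsilon$.*
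2. *There is a linear functional $\Lambda$, depending only on $v|_\Gamma$, with $|\Lambda(v)-\Lambda(Sv)|\le C\varepsilon^{1/2}\|v\|$ on $X$.*
3. *There is a continuous piecewise affine $\psi$ on $D\setminus\{0\}$, vanishing on $\partial\Omega$, with $S\psi=\psi$, $|\Lambda(\psi)|\ge c$, and $|\psi|+|\nabla\psi|\le C$ on $D_0$.*

*Then, given $\delta>0$, for sufficiently small $\varepsilon$ there is $u\in C_c^\infty(\Omega)$ for which the lower bounds of Theorem B hold along a subsequence of $(\mathcal T_j)$.*

*Proof. Step 1: an eigenvalue near 1.* Let $X_0=\{v\in X:v|_\Gamma=0\}$ and $H=X_0^\perp$. The dimension $N$ of $H$ is finite and independent of $\varepsilon$.

For $\varphi\in X_0$, the zero extension of $\varphi\circ\Phi^{-1}$ from $\Phi D$ belongs to $X_0$. A change of variables therefore shows that $SH\subset H$. Also $\|S\|\le1$.

Let $n=\lceil\varepsilon^{-1/2}\rceil$ and $\chi(x)=\min\{1,(2+n^{-1}\log_2|x|)_+\}$. Let $v$ be the piecewise affine nodal interpolant of $\chi\psi$. For small $\varepsilon$ we have $v=\psi$ on $\Gamma$.

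On $D_0$, the function $S^jv$ interpolates $(\chi\circ\Phi^j)\psi$, and $\chi\circ\Phi^j$ oscillates by at most $C/n$. By hypotheses 1 and 3,
$$\|\nabla S^jv\|_{L^2(D_0)}^2\le C(1+n^{-2}\varepsilon^{-1})\le C.$$
The left side vanishes for $j>2n+C$. Summing over $j$ gives $\|v\|^2\le C\varepsilon^{-1/2}$.

Since $\Lambda$ vanishes on $X_0$, its norm on $H$ is at least $c\varepsilon^{1/4}$. By hypothesis 2, the norm of $\Lambda\circ(I-S)$ is at most $C\varepsilon^{1/2}$. So the least singular value of $I-S$ on $H$ is at most $C\varepsilon^{1/4}$, and the others are at most 2. Hence $|\det(I-S)|\le C\varepsilon^{1/4}$, and $S|_H$ has an eigenvalue $\nu$ with
$$|1-\nu|\le C\varepsilon^{1/(4N)}.$$

Fix $\varepsilon$ so that $|\nu|\ge2^{-\delta}$. From now on constants may depend on $\varepsilon$. Let $w$ be a normalized, possibly complex, eigenfunction. Then
$$\|\nabla w\|_{L^2(\Phi^jD)}=|\nu|^j.\tag{19}$$
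The left side tends to zero, so $|\nu|<1$.

*Step 2: smooth data.* Extend $w$ to a $\mathcal T_\infty$ finite element function on $\Omega$ that vanishes on $\partial\Omega$. Put $U=\Omega\setminus D$. This set is connected and borders every facet of $\Omega$ in a relatively open set.

Consider finite element functions $\varphi$ on $\mathcal T_\infty$ with finite energy and zero boundary values. Since $w\perp X_0$, the number $(\nabla w,\nabla\varphi)$ depends only on $\varphi|_U$. These restrictions form a finite-dimensional space $Y$.

Every functional on $Y$ has the form $(\nabla u,\nabla\,\cdot\,)$ with $u\in C_c^\infty(U)$. Otherwise some nonzero $\varphi\in Y$ would be weakly harmonic in $U$. By analyticity it would be a single harmonic polynomial. That polynomial would vanish on every facet of $\Omega$, and hence be zero. We thus obtain $u\in C_c^\infty(U)$ with
$$(\nabla u,\nabla\varphi)=(\nabla w,\nabla\varphi)\quad\text{for all such }\varphi.\tag{20}$$

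*Step 3: finite meshes.* Let $w_j\in V_j$ equal $w$ outside $\Phi^jD$ and vanish at the Lagrange nodes in $\Phi^jD\setminus\Phi^j\Gamma$. Conversely, for $\varphi\in V_j$, define a function $\tilde\varphi$ on $\mathcal T_\infty$ by the same rule. Scaling and finite dimensionality give
$$\|\nabla w_j\|_{L^2(\Phi^jD)}\le C|\nu|^j,\qquad\|\nabla\tilde\varphi\|_{L^2(\Phi^jD)}\le C\|\nabla\varphi\|_{L^2(\Phi^jD)}.$$
By (20),
$$(\nabla(R_ju-w_j),\nabla\varphi)=\int_{\Phi^jD}\big(\nabla w\cdot\nabla\tilde\varphi-\nabla w_j\cdot\nabla\varphi\big).$$
Hence $\|\nabla(R_ju-w_j)\|_2\le C|\nu|^j$.

Let $Z_j=\Phi^{j-m}D\setminus\Phi^jD$. On $Z_j$ we have $w_j=w$, and (19) gives $\|\nabla w\|_{L^2(Z_j)}=|\nu|^j(|\nu|^{-2m}-1)^{1/2}$. For a large fixed $m$ and all $j\ge m$, it follows that
$$\|\nabla R_ju\|_{L^2(Z_j)}\ge|\nu|^j\ge ch_j^\delta.$$
The same bound, with a smaller constant, holds for the real or the imaginary part of $u$ along a subsequence.

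The set $Z_j$ consists of a bounded number of simplices of diameter comparable to $h_j$. Hölder's inequality gives the lower bound for $\|\nabla R_ju\|_p$. An inverse estimate gives the one for $\|R_ju\|_\infty$. ∎

### 4.2 Newest vertex bisection in the plane

Let $\Omega=(0,4)\times(-2,2)$ and $\Phi=\frac12I$. Put
$$a_0=(0,-2),\quad a_1=(2,0),\quad a_2=(4,\varepsilon),\quad a_3=(0,2).$$
The initial mesh consists of $T_i=[0,a_{i-1},a_i]$ for $i=1,2,3$, together with
$$[a_0,(4,-2),a_1],\qquad[a_1,(4,-2),a_2],\qquad[a_2,(4,2),a_3].$$
The refinement edge is $[0,a_1]$ for $T_1$ and $T_2$, and the boundary edge for each other triangle. This labelling satisfies the usual matching condition.

Repeatedly bisect the triangles containing 0. Two rounds replace $[0,a,b]$, with refinement edge $[0,a]$, by
$$[a/2,a,b],\qquad[a/2,b,b/2],\qquad[0,a/2,b/2].$$
The last triangle has refinement edge $[0,a/2]$. This produces a self-similar mesh $\mathcal T_\infty$. Take $D=\frac12(T_1\cup T_2\cup T_3)$. Then $\mathcal T_j$ is the conforming NVB mesh obtained after $2j+2$ rounds.

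The only triangles of $D_0$ that degenerate as $\varepsilon\to0$ are the two forming the trapezoid $Z=\overline{\frac12T_2\setminus\frac14T_2}$. It is the image of a fixed triangulated trapezoid $\hat Z$ under $(x,t)\mapsto(x,\varepsilon t)$. This gives hypothesis 1.

On the edge $[a_1/2,a_2/2]$ write $v(x,y)=\pi(x)$, with $\pi$ a polynomial, and set $\Lambda(v)=\pi(0)$. Suppose $\partial_yv=0$ on $Z$. The common edge of its two triangles is not vertical, so $v=\pi(x)$ on all of $Z$. Then $\Lambda(Sv)=\pi(0)=\Lambda(v)$. For general $v$, put $\hat v(x,t)=v(x,\varepsilon t)$. Finite dimensionality on $\hat Z$ gives
$$|\Lambda(v)-\Lambda(Sv)|\le C\|\partial_t\hat v\|_{L^2(\hat Z)}\le C\varepsilon^{1/2}\|\nabla v\|_{L^2(Z)}.\tag{21}$$
This is hypothesis 2.

For hypothesis 3, let $\psi$ equal 1 at the vertices on the rays through $a_1$ and $a_2$, and 0 at those on $\partial\Omega$. Then $\psi=1$ on $Z$ and $\Lambda(\psi)=1$. So Proposition 4 applies for every $k$.

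*Meshes with $h_{\max}\to0$.* Fix $p>2$, take $\delta<1-2/p$, and fix the corresponding $\varepsilon$. Let $\mathcal T_{i,j}$ result from $2i$ rounds of uniform bisection followed by $2j$ rounds at the origin. For each $i$, Steps 2 and 3 apply with $2^{-i}D$ and the rescaled eigenfunction. So $\sup_j\|\nabla R_{i,j}u\|_p=\infty$ for some $u\in C_c^\infty(\Omega)$.

By the Banach–Steinhaus theorem, this holds for a residual set of $u$ in the Fréchet space of smooth functions on $\mathbb R^2$ supported in $\bar\Omega$. By Baire's theorem, one $u$ works for all $i$. Choose $j(i)$ with $\|\nabla R_{i,j(i)}u\|_p\ge i$.

### 4.3 Unbounded discrete solutions in three dimensions

Let $k=1$, $\Phi(x,y,t)=\frac12(x,-y,t)$, and
$$\Omega=\{0<x<4,\ |y|<3x,\ |t|<x\}.$$

*A planar subdivision.* In the plane $t=0$ put
$$p_0=(1,1),\qquad s_0=(\sigma,2\sigma),\qquad r_0=(\sigma,3\sigma),\qquad\sigma=\frac{4+4\sqrt2}{5+2\sqrt2}\approx1.234.$$
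For $j\in\mathbb Z$, let $p_j,s_j,r_j$ be their images under $\Phi^j$. The pentagons $\Pi_j=[s_j,p_j,p_{j+1},p_{j+2},s_{j+2}]$ are strictly convex. They lie alternately above and below the zigzag through the $p_j$, and they tile $\{x>0,\ |y|\le2x\}$. Adding the triangles $[r_j,s_j,s_{j+2}]$ and $[r_j,s_{j+2},r_{j+2}]$ gives a tiling of $\{x>0,\ |y|\le3x\}$.

The affine function $\mu=3x+y-1$ satisfies $\mu(s_1)=(\sigma-2)/2$ and $\mu(s_2)=(5\sigma-4)/4$. Thus, by the choice of $\sigma$,
$$\mu(p_1)=\mu(p_2)=0,\qquad\mu(s_2)=-\sqrt2\,\mu(s_1)\ne0.\tag{22}$$

*The mesh.* Over each planar tile take the three convex cells given by $t/x\in[-1,0]$, $[0,\varepsilon]$ and $[\varepsilon,1]$. Intersect them with $\bar\Omega$ and take the barycentric subdivision.

Let $D$ consist of the origin and the cells with $j\ge0$. Its outer surface $\Gamma$ lies over the broken line $r_0s_0p_0p_1s_1r_1$. Along this line $y/x$ decreases strictly from 3 to $-3$, so each ray meets $\Gamma$ once.

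We modify the mesh inside the thin cell $Z$ over $\Pi_0$. This cell is the image of
$$\hat Z=\{(x,y)\in\Pi_0,\ 0\le t\le x\}$$
under $t\mapsto\varepsilon t$. Keep the triangulation of $\partial\hat Z$, and cone it from an interior point $o$. Choose $o$ outside the finitely many vertical planes that contain a nonvertical edge of $\partial\hat Z$, where vertical means parallel to the $t$-axis. Transfer this triangulation to $\Phi^jZ$ for all $j\ge0$.

All thin cells in $D_0$ are fixed cells compressed by the factor $\varepsilon$ in one direction. The other cells are uniformly nondegenerate. This gives hypothesis 1.

*Hypothesis 2.* Suppose $\hat v$ is continuous and piecewise affine on $\hat Z$, with $\partial_t\hat v=0$. If two boundary triangles share a nonvertical edge, their cones share a nonvertical face. So $\hat v$ is the same affine function of $(x,y)$ on both cones. The vertical edges form finitely many disjoint segments, which do not disconnect $\partial\hat Z$. Hence $\hat v$ is affine on all of $\hat Z$.

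In the plane $t=0$, let $b_v$ be the affine interpolant of $v$ at $s_0,p_0,p_1$, and set
$$\Lambda(v)=v(s_1)-b_v(s_1).$$
Suppose $v$ is affine on $\Pi_0$. Its interpolant at $s_1,p_1,p_2$ is then $b_v+\tau\mu$, where $\tau\mu(s_1)=\Lambda(v)$. By (22),
$$\Lambda(Sv)=2^{-1/2}\big(v(s_2)-(b_v+\tau\mu)(s_2)\big)=-2^{-1/2}\tau\mu(s_2)=\Lambda(v).$$
Thus $\Lambda(v)-\Lambda(Sv)$ depends only on $v|_Z$, and it vanishes when $\partial_tv=0$ on $Z$. Hypothesis 2 follows as in (21).

*Hypothesis 3.* There is an affine function $b$ with $\sqrt2\,b\circ\Phi^{-1}-b=\mu$. Indeed, the map $b\mapsto\sqrt2\,b\circ\Phi^{-1}$ on planar affine functions has eigenvalues $\sqrt2$ and $\pm2\sqrt2$.

Put $b_j=2^{j/2}b\circ\Phi^{-j}$. By (22):

- $b_1-b_0=\mu$ vanishes on $\Pi_0\cap\Pi_1=[p_1,p_2]$;
- $b_2-b_0=\mu+\sqrt2\,\mu\circ\Phi^{-1}$ vanishes on $\Pi_0\cap\Pi_2=[p_2,s_2]$.

So setting $\psi=b_j$ on $\Pi_j$ defines a continuous function. Extend it affinely to the planar triangles with $\psi(r_j)=0$, and independently of $t$ to the thin cells. Give it the value zero at all remaining vertices.

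Then $S\psi=\psi$, $\psi=0$ on $\partial\Omega\cap D\setminus\{0\}$, and $\Lambda(\psi)=\mu(s_1)\ne0$. Its gradient on $D_0$ is bounded uniformly in $\varepsilon$. So Proposition 4 applies.

### 4.4 Exponents below 2

Choosing $\delta$ small proves instability for any given $p>2$. On a convex domain and for $1<p<\infty$,
$$\|\nabla v\|_p\le C\sup_\varphi\frac{(\nabla v,\nabla\varphi)}{\|\nabla\varphi\|_{p'}}\qquad(v\in W^{1,p}_0,\ \varphi\in W^{1,p'}_0)$$
by [Fr]. Since $(\nabla Ru,\nabla\varphi)=(\nabla u,\nabla R\varphi)$, stability in $W^{1,p'}$ would imply stability in $W^{1,p}$. This completes the proof of Theorem B. ∎

## 5. Continuous coefficients

**Proof of Theorem C.** For each constant matrix $A_0\in A(\bar\Omega)$, the following hold uniformly in the mesh:

- (i) $P_{A_0}$ is bounded on every $L^p(\omega)$ with $1<p<\infty$ and $\omega\in A_p$.
- (ii) If $F=0$ on a ball $2B$, then $\|P_{A_0}F\|_{L^\infty(B\cap\Omega)}\le C(A_0,B,s)\|F\|_s$ for every $s>1$.

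In case 2 these were proved in Section 3; see (18) for (ii).

In case 1, let $u$ solve $\operatorname{div}(A_0\nabla u)=\operatorname{div}F$ with zero boundary values. After a linear change of variables, [DRS1] gives $|P_{A_0}F|\le CM[\nabla u]$. Also $\|\nabla u\|_{L^p(\omega)}\le C\|F\|_{L^p(\omega)}$ by [DDO, Corollary 2.7]. This proves (i).

The Green function of a convex domain satisfies $|\nabla_x\nabla_y\mathcal G|\le C|x-y|^{-d}$ [Fr]. In the situation of (ii), this gives $|\nabla u|\le C\|F\|_1$ on $\frac32B$. Together with $\|\nabla u\|_1\le C\|F\|_s$, it bounds $M[\nabla u]$ on $B$ and proves (ii).

Fix $p$ and $\omega$. The identity $P_{A_1}=P_{A_0}+P_{A_0}(A_0-A_1)P_{A_1}$ shows that the bound in (i) is locally uniform in $A_0$. By compactness, one constant $C_0$ works for all $A_0\in A(\bar\Omega)$.

Given $\epsilon>0$, cover $\bar\Omega$ by finitely many balls $B_m$ centred at points $x_m\in\bar\Omega$. Choose them so that the overlap of the $2B_m$ is bounded in terms of $d$, and $|A-A_m|\le\epsilon$ on $2B_m\cap\Omega$, where $A_m=A(x_m)$. The field $G=P_AF$ satisfies
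$$G=P_{A_m}F+P_{A_m}\big(1_{2B_m}(A_m-A)G\big)+P_{A_m}\big(1_{\Omega\setminus2B_m}(A_m-A)G\big).$$
On $B_m$, estimate the first two terms by (i) and the last by (ii). Summing $p$-th powers gives
$$\|G\|_{L^p(\omega)}\le C_\epsilon\|F\|_{L^p(\omega)}+C(d)\,C_0\,\epsilon\,\|G\|_{L^p(\omega)}+C_{\epsilon,s}\|G\|_s.$$
For small $\epsilon$ the middle term is absorbed.

Taking $\omega=1$ and $s=2$, the energy estimate gives the $L^p$ bound for $p>2$. Duality gives it for all $1<p<\infty$. For general $\omega\in A_p$, choose $s>1$ such that $L^p(\omega,\Omega)$ embeds in $L^s(\Omega)$. Then $\|G\|_s\le C\|F\|_s\le C\|F\|_{L^p(\omega)}$. ∎

This also removes the small oscillation hypothesis from the nonlinear a priori bound of [MOS]. Their structure conditions imply $|\mathbf a(x,\xi)-A(x)\xi|\le\epsilon|\xi|+C_\epsilon$ for every $\epsilon>0$. A Galerkin solution of $\operatorname{div}\mathbf a(x,\nabla u)=\operatorname{div}F$ satisfies
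$$\nabla u_h=P_A\big(F+A\nabla u_h-\mathbf a(\cdot,\nabla u_h)\big).$$
In either case of Theorem C, absorption gives $\|\nabla u_h\|_{L^p(\omega)}\le C(1+\|F\|_{L^p(\omega)})$.
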